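\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newcommand{\TV}{\operatorname{TV}}
\newcommand{\Ent}{\operatorname{Ent}}
\newcommand{\PM}{\operatorname{pm}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\newcommand{\cP}{\mathcal P}
\newcommand{\cN}{\mathcal N}
\newcommand{\cD}{\mathcal D}
\newcommand{\eK}{\mathbf K}

\title{Exponentially small singular values of Kasteleyn matrices}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the bottom of the spectrum of $KK^*$, where $K$ is the Kasteleyn matrix of a simply connected region of size $n$ in the square or honeycomb lattice. We prove that the number of singular values below $e^{-2tn}$, divided by $n$, converges for every $t>0$. The limit is obtained by maximizing the tiling entropy with a total variation penalty on the boundary height. On the logarithmic scale, these singular values are distributed as the squares of the small zeros of the matching polynomial. This answers, at the exponential scale, a question of Propp on the meaning of the spectrum, and gives the distribution of edge state energies in graphene flakes. For the Aztec diamond and the regular hexagon we solve the variational problem. The limiting density is a ratio of complete elliptic integrals.
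\end{abstract}

\section{Introduction}

A \emph{Kasteleyn matrix} $K$ of a planar bipartite graph is a signed adjacency matrix whose determinant counts perfect matchings. The signs can be chosen in many ways, but the spectrum of $KK^*$ does not depend on the choice. Problem 6 in Propp's list \cite{Pr} asks for the significance of this spectrum. The question also has a physical reading. On the honeycomb lattice no signs are needed, and the singular values of $K$ are the positive energy levels of a graphene flake in the tight-binding model.

Take a region of diameter of order $n$. It has order $n^2$ singular values, and their empirical distribution converges to that of the infinite lattice, whatever the shape. Their product is the number of tilings, whose logarithm does depend on the shape at order $n^2$ \cite{CKP}. The effect of the boundary, including the arctic circle phenomenon, must therefore be carried by a vanishing proportion of very small singular values. In this paper we determine how these are distributed.

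\subsection{Small singular values and the boundary height}

The boundary height function of a tiling is fixed by the region. Suppose that we allow it to change, at a cost of $t$ per unit of total variation, and maximize the entropy minus this cost. We show that the total variation spent by the maximizer is twice the limit of $n^{-1}$ times the number of singular values below $e^{-2tn}$. As $t$ decreases from $\infty$ to $0$, the maximizer passes from the usual limit shape to a flat surface. In particular, exponentially small singular values occur in numbers of order $n$ exactly when the limiting boundary height is not constant.

\subsection{The Aztec diamond and the hexagon}

For the Aztec diamond of order $n$ and the regular hexagon of side $n$, the maximizer can be written down. Each region has about $n$ exponentially small singular values. Apart from $o(n)$ exceptions, they spread over the exponential scales from $1$ to $2^{-n}$ for the diamond, and from $1$ to $(16/27)^n$ for the hexagon.

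\subsection{Previous work on the spectrum}

Saldanha \cite{Sa} responded to Propp's question by interpreting the coefficients of the characteristic polynomial of $KK^*$ as signed counts. In the physics literature, Akhmerov and Beenakker \cite{AB} computed the density of zero energy states along a straight edge of any direction. Wimmer, Akhmerov and Guinea \cite{WAG} used it to count edge states in a finite flake, and estimated their splitting heuristically. Hexagonal flakes were studied numerically in \cite{HMA}, among other places. We know of no earlier limit theorem for the distribution of the exponentially small singular values, even for the hexagon.

The closest rigorous results concern a continuum operator. Sj\"ostrand and Vogel \cite{SV} and Hitrik, Sj\"ostrand and Vogel \cite{HSV} proved Weyl laws for the exponentially small singular values of a weighted $\bar\partial$ operator on a torus. In \cite{HSV} the count comes from a double obstacle problem for an auxiliary weight. The constraint $|g|\le t$ below is the lattice counterpart of that idea. Our obstacle problem is nonlinear, and our proof counts matchings instead of constructing quasimodes.

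We rely on the variational principle of Cohn, Kenyon and Propp \cite{CKP}, and on the duality between entropy and the Ronkin function \cite{KOS}. The explicit solution uses the complex Burgers method of Kenyon and Okounkov \cite{KO}; see also \cite{KP}. Boundary monomers were treated by Pfaffians in \cite{GJL}, and boundary dents in the Aztec diamond and the hexagon were studied in \cite{CK}.

\section{Results}

We prove three kinds of statement:
\begin{enumerate}
\item[(1)] a limit law for the small singular values in a general region (Theorem \ref{main});
\item[(2)] the same law for the zeros of the matching polynomial (also Theorem \ref{main});
\item[(3)] closed formulas for the Aztec diamond and the hexagon (Theorem \ref{explicit}).
\end{enumerate}

\subsection{Definitions}

\subsubsection{Regions and height functions}

Let $d=4$ for the square lattice and $d=3$ for the honeycomb lattice. Identify $\mathbb R^2$ with $\mathbb C$, and write $\omega^s=e^{2\pi is/d}$. We embed the lattice so that the white neighbours of a black vertex $b$ are the points $b+e_j$, where
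\[
e_j=a\,\omega^{-j-1/2},\qquad j\in\mathbb Z/d,\qquad a^2=\tfrac2d\cot\tfrac\pi d .
\]
There is then one black vertex per unit area. Each vertex is the centre of a square or triangular \emph{cell}. The corners of the cells are called \emph{nodes}.

A \emph{region} $D$ is a finite union of closed cells homeomorphic to a closed disc. Its graph $G$ is the connected subgraph induced by the centres of these cells. A \emph{port} is a lattice edge with exactly one endpoint in $G$, and it has the colour of that endpoint. Ports are ordered counterclockwise along $\partial D$. A \emph{covering} is a set of edges of $G$ and ports that contains each vertex of $G$ exactly once. Perfect matchings are the coverings that use no port. We write $\PM(G)$ for their number.

A covering $M$ has a \emph{height function} on the nodes of $D$, defined up to a constant. Along a cell side that crosses an edge $e$, with the black end of $e$ on the left, the height changes by $\mathbf 1_{e\in M}-1/d$. We fix the constants so that any two height functions of $D$ differ by an integer at each node. Then height functions are closed under integer shifts, maxima and minima. All perfect matchings give the same boundary height $H^0$. For a covering with height $H$, the difference $H-H^0$ jumps by $+1$ at each black port of $M$ and by $-1$ at each white port of $M$, and is otherwise constant along $\partial D$.

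We consider regions $D_n$, with graphs $G_n$, under the following assumptions.
\begin{enumerate}
\item[(A1)] $G_n$ has a perfect matching and $O(n)$ ports.
\item[(A2)] There are a Lipschitz Jordan domain $\Omega$, a continuous function $h_0$ on $\partial\Omega$, and counterclockwise parametrizations $\gamma_n,\gamma$ of $\partial D_n,\partial\Omega$, such that $\gamma_n/n\to\gamma$ and $(H_n^0\circ\gamma_n)/n\to h_0\circ\gamma$ uniformly.
\end{enumerate}
In (A2), heights are interpolated linearly. We write $\TV(f)$ for the total variation of $f$ around $\partial\Omega$. By (A1), $\TV(h_0)<\infty$.

\subsubsection{The Kasteleyn matrix and the matching polynomial}

Set $K(b,b+e_j)=c_j$, where $c_j=1$ if $d=3$, and $(c_0,c_1,c_2,c_3)=(1,i,1,i)$ if $d=4$. Let $K_n$ be the restriction of $K$ to $G_n$. It is an $N\times N$ matrix with $N=O(n^2)$, and we denote its singular values by $s_1,\dots,s_N$.

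Let $Z_n(\varepsilon)$ be the sum, over all matchings of $G_n$, of $\varepsilon$ raised to the number of unmatched vertices. By the Heilmann--Lieb theorem \cite{HL}, the matching polynomial of $G_n$ has real zeros $\pm\theta_1,\dots,\pm\theta_N$. We take $\theta_j>0$, so that
\begin{equation}\label{HL}
Z_n(\varepsilon)=\prod_{j=1}^N(\varepsilon^2+\theta_j^2).
\end{equation}

\subsubsection{Entropy}

Let $\cP$ be the convex hull of the $e_j$. The \emph{Ronkin function} $R(\xi)$ is the mean over $\vartheta\in\mathbb R^2$ of the periodic function $\log|\sum_jc_je^{\langle\xi+i\vartheta,e_j\rangle}|$. For $J\in\cP$, put $\sigma(J)=\inf_\xi(R(\xi)-\langle\xi,J\rangle)$. The \emph{current} of a function $h$ is $\nabla^\perp h=(\partial_2h,-\partial_1h)$.

We use the following known facts. They are proved in \cite{CKP} for dominoes; see \cite{Go} for lozenges, and \cite{KOS} for the Ronkin function.

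\begin{theorem}[\cite{CKP,Go,KOS}]\label{known}
\leavevmode
\begin{enumerate}
\item[(i)] The function $\sigma$ is continuous on $\cP$, strictly concave in the interior, zero on $\partial\cP$, and maximal only at $0$. Moreover $R(\xi)=\max_{J\in\cP}(\sigma(J)+\langle\xi,J\rangle)\ge R(0)$.
\item[(ii)] Suppose that the numbers $e^{\langle\xi,e_j\rangle}$ are proportional to the sides of a convex polygon inscribed in a circle, and that the $j$th side cuts off an arc of angle $2\pi p_j$. Then the maximum in (i) is attained at $J=\sum_jp_je_j$.
\item[(iii)] For $J\in\cP$ and $\eta>0$ there are $\delta>0$ and $\ell_0$ with the following property. Let $Q$ be a square of side $\ell\ge\ell_0$. Let $H$ be a height function that is within $\delta\ell$ of an affine function of current $J$ on the concentric square of side $2\ell$. Then at least $\exp(\ell^2(\sigma(J)-\eta))$ height functions agree with $H$ outside $Q$.
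\end{enumerate}
\end{theorem}

A Lipschitz function $h$ on $\overline\Omega$ is \emph{admissible} if $\nabla^\perp h\in\cP$ almost everywhere. No boundary condition is imposed. Put $\Ent(h)=\int_\Omega\sigma(\nabla^\perp h)$ and
\begin{equation}\label{F}
F(t)=\max_{h\text{ admissible}}\bigl(\Ent(h)-t\,\TV(h-h_0)\bigr),\qquad t>0.
\end{equation}
The maximum exists. Indeed, admissible functions are compact modulo constants, $\Ent$ is upper semicontinuous, and $\TV$ is lower semicontinuous.

\subsection{The limit law}

\begin{theorem}\label{main}
Assume (A1) and (A2). For each $t>0$, the number
\[
\cN(t)=\tfrac12\TV(h_t-h_0)
\]
is the same for all maximizers $h_t$ in \eqref{F}, and
\begin{equation}\label{weyl}
\lim_{n\to\infty}\frac{\#\{j:s_j\le e^{-2tn}\}}n
=\lim_{n\to\infty}\frac{\#\{j:\theta_j\le e^{-tn}\}}n=\cN(t).
\end{equation}
The function $\cN$ is continuous and nonincreasing, $F'=-2\cN$, and $\cN(0+)=\frac12\TV(h_0)$.
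\end{theorem}

The adjacency matrix of a honeycomb region has eigenvalues $\pm s_j$. The last formula therefore counts $n\TV(h_0)$ edge states, in agreement with the density found in \cite{AB}.

\subsection{Explicit formulas}

Let $m=4$ for the Aztec diamond of order $n$, and $m=6$ for the regular hexagon of side $n$. Put $c=\cot^2(\pi/m)$, which equals $1$ and $3$, respectively. Let $\eK(k)$ be the complete elliptic integral of the first kind with modulus $k$, and write $\eK'(k)=\eK(\sqrt{1-k^2})$. Define
\[
b(k)=\frac2\pi\int_0^\pi\Bigl(\frac{1+k\cos\vartheta}{1-k\cos\vartheta}\Bigr)^{1/m}d\vartheta,\qquad 0\le k<1 .
\]

\begin{theorem}\label{explicit}
For these two regions, the graph of $\cN$ is parametrized by $k\in(0,1)$ through
\begin{equation}\label{param}
t=\frac cm\int_k^1\eK'(\kappa)\,b'(\kappa)\,d\kappa,\qquad
\cN(t)=\frac c\pi\int_0^k\eK(\kappa)\,b'(\kappa)\,d\kappa .
\end{equation}
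As $k$ increases, $t$ decreases from $t_*$ to $0$. Here $e^{-2t_*}=1/2$ for the Aztec diamond and $e^{-2t_*}=16/27$ for the hexagon. We have $\cN(0+)=1$, and $\cN(t)=0$ for $t\ge t_*$. On $(0,t_*)$ the limiting density is
\[
-\cN'(t)=\frac m\pi\,\frac{\eK(k)}{\eK'(k)} .
\]
\end{theorem}

\subsection{Plan of the paper}

Section \ref{discrete} contains two lemmas about finite regions. The first bounds $\det(\varepsilon^4+K_nK_n^*)$ above and below by matching counts. The second removes superfluous ports from a covering. In Section \ref{asymp} we show that the two bounds agree at order $n^2$, and deduce Theorem \ref{main}. Theorem \ref{explicit} is proved in Section \ref{solve}, and Section \ref{discuss} describes what remains open.

\section{Finite regions}\label{discrete}

\subsection{Minors and matchings}

Let $Y_n(\varepsilon)$ be the maximum of $\varepsilon^{|S|}\PM(G_n-S)$ over all sets $S$ of vertices of $G_n$ that are incident to ports.

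\begin{lemma}\label{sandwich}
For $\varepsilon>0$ we have $Y_n(\varepsilon)\le\det(\varepsilon^4+K_nK_n^*)^{1/2}\le Z_n(\varepsilon)$.
\end{lemma}

\begin{proof}
By the Cauchy--Binet formula,
\begin{equation}\label{CB}
\det(\varepsilon^4+K_nK_n^*)=\sum_S\bigl(\varepsilon^{|S|}\,|\det K_{G_n-S}|\bigr)^2 ,
\end{equation}
where $S$ runs over the sets with equally many black and white vertices. We always have $|\det K_{G_n-S}|\le\PM(G_n-S)$, which gives the upper bound.

Suppose that every vertex of $S$ is incident to a port. Since $D_n$ is a disc, no cycle of $G_n-S$ encloses a vertex of $S$ or a vertex outside $G_n$. Hence a cycle in the symmetric difference of two perfect matchings of $G_n-S$ encloses an even number of lattice vertices. Kasteleyn's argument \cite{Ka} then gives $|\det K_{G_n-S}|=\PM(G_n-S)$. Keeping one term of \eqref{CB} gives the lower bound.
\end{proof}

\subsection{Removing superfluous ports}

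A covering that approximates a given height profile may use many more ports than the profile requires, because black and white ports can alternate on a small scale. Each port will cost a factor $e^{-tn}$, so we must remove this excess with the sharp constant.

\begin{lemma}\label{ports}
Let $G$ be the graph of a region, and suppose that $G$ has a perfect matching. Let $M$ be a covering. For a set $P$ of ports, let $\chi(P)$ be the number of black ports of $M$ in $P$ minus the number of white ports of $M$ in $P$. Divide all ports into $q$ consecutive blocks $I_1,\dots,I_q$. Let $v_i$ be the maximum of $-\chi(P)$ over unions $P$ of at most $q$ intervals of $I_i$, the empty set included.

Then there is a covering with the same values $\chi(I_1),\dots,\chi(I_q)$ that uses at most $2\sum_iv_i$ ports.
\end{lemma}

\begin{proof}
Orient all edges and ports from black to white. Replace the outer endpoint of each port in $I_i$ by a new vertex $i$. Give each black vertex supply $1$, each white vertex demand $1$, and the vertex $i$ demand $\chi(I_i)$. Ports have cost $1$ and edges of $G$ have cost $0$. The covering $M$ is a feasible flow, so there is an integral flow of minimum cost. This flow is a covering with the required values of $\chi$.

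By linear programming duality, it is enough to show that
\begin{equation}\label{dualLP}
\sum_wy(w)-\sum_by(b)+\sum_i\chi(I_i)\,y(i)\le2\sum_iv_i
\end{equation}
for every potential $y$ that satisfies
\[
y(w)\le y(b)\ \text{ on edges},\qquad y(i)\le y(b)+1\ \text{ on black ports of }I_i,\qquad y(w)\le y(i)+1\ \text{ on white ports of }I_i .
\]

Fix a real number $s$, and let $X=\{v\in G:y(v)>s\}$. Call $I_i$ \emph{high} if $y(i)>s+1$, \emph{low} if $y(i)\le s-1$, and \emph{middle} otherwise. Let $\Delta(X)$ be the number of white vertices in $X$ minus the number of black ones. We have $\Delta(G)=0$ and $\sum_i\chi(I_i)=0$. So the left side of \eqref{dualLP} is the integral over $s$ of $\Delta(X)+\sum_{\text{high}}\chi(I_i)$. Each block is middle for an interval of $s$ of length $2$. It therefore suffices to prove
\begin{equation}\label{level}
\Delta(X)+\sum_{\text{high}}\chi(I_i)\le\sum_{\text{middle}}v_i .
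\end{equation}

The set $X$ has three properties. It is \emph{closed}, meaning that it contains all neighbours in $G$ of its white vertices. It contains the vertex of every high black port. It contains the vertex of no low white port. Since $G$ has a perfect matching, each component of a closed set has $\Delta\le0$, and each component of its complement has $\Delta\ge0$.

Delete from $X$ the components that have no high black port. Then add to $X$ the components of the complement that have no low white port. These operations preserve the three properties and do not decrease $\Delta(X)$. Since $G$ is connected, we may now assume that either $X=G$, or every component of $X$ has a high port and every component of $G-X$ has a low port.

Let $P$ be the set of ports incident to $X$. As $X$ is closed, $M$ covers each white vertex of $X$ by a port or by an edge inside $X$. Hence $\Delta(X)\le-\chi(P)$. The other two properties give $\chi(P\cap I_i)\ge\chi(I_i)$ for high blocks, and $\chi(P\cap I_i)\ge0$ for low blocks.

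It remains to see that $P\cap I_i$ consists of at most $q$ intervals when $I_i$ is middle. This is clear if $X=G$. Otherwise, take ports $p_1<\dots<p_r$ of $I_i$ that lie alternately in $P$ and outside $P$. Join those in $P$ to high ports by paths in $X$, and join the others to low ports by paths in $G-X$. Consecutive paths are disjoint curves in the disc $D$. Their far endpoints therefore move monotonically along the boundary outside $I_i$, and they change block at every step. Thus $r\le q-1$. This proves \eqref{level}.
\end{proof}

\section{Asymptotics of the partition function}\label{asymp}

Fix $t>0$. For a Lipschitz function $g$ on $\overline\Omega$, set
\[
\cD(g)=\int_\Omega R(\nabla g)-\oint_{\partial\Omega}g\,dh_0 .
\]

\subsection{The upper bound}

\begin{prop}\label{upper}
If $g$ is smooth on $\mathbb R^2$ and $|g|\le t$, then $\limsup n^{-2}\log Z_n(e^{-tn})\le\cD(g)$.
\end{prop}

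\begin{proof}
Put $g_n(v)=ng(v/n)$, and let $Q_n=\sum_wg_n(w)-\sum_bg_n(b)$, with sums over $G_n$. Share each term equally among the $d$ lattice edges at its vertex. Since $\sum_je_j=0$, the edges of $G_n$ contribute $O(n)$ in total. The height $H_n^0$ changes by $1/d$ at a white port and by $-1/d$ at a black port. So the ports contribute a Stieltjes sum of $g_n$ against $H^0_n$. By (A1) and (A2),
\begin{equation}\label{Qn}
Q_n=n^2\oint g\,dh_0+o(n^2).
\end{equation}
If a matching $M$ has $r$ unmatched vertices, then $|g_n|\le tn$ gives
\begin{equation}\label{gauge}
e^{-tnr}\le e^{-Q_n}\prod_{bw\in M}e^{g_n(w)-g_n(b)} .
\end{equation}
There are $e^{O(n^2)}$ matchings, and $Z_n\ge1$. We may therefore discard the matchings with $r>Cn$, for a large constant $C$.

Fix $\ell$, and divide the lattice into boxes of $\ell\times\ell$ fundamental domains. A box is \emph{good} for $M$ if it lies in $G_n$ and has no unmatched vertex. Only $O(n)$ of the boxes that meet $G_n$ are not good. Their positions, contents and weights contribute a factor $e^{O(n\log n)}$.

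Let $W_\ell(\xi)$ count the assignments of partners to the black vertices of a box that can occur in a good box, with weight $e^{\langle\xi,e_j\rangle}$ for an edge of direction $e_j$. In each box, we replace the weights in \eqref{gauge} by those of a constant gradient. The total error is a factor $e^{O(n)}$. Using \eqref{Qn}, we obtain
\[
\limsup n^{-2}\log Z_n(e^{-tn})\le\int_\Omega\ell^{-2}\log W_\ell(\nabla g)-\oint g\,dh_0 .
\]

The functions $\ell^{-2}\log W_\ell$ are uniformly Lipschitz, so it remains to show that $\limsup_\ell\ell^{-2}\log W_\ell(\xi)\le R(\xi)$ for each $\xi$. The edges leaving the box contribute a factor $e^{O(\ell)}$. Once they are fixed, we are counting perfect matchings of the box with some boundary vertices removed. As in Lemma \ref{sandwich}, their weighted number is the absolute value of a minor of the weighted Kasteleyn matrix. Let $K_\xi$ be this matrix on the torus with $(\ell+2)^2$ fundamental domains. The minor is obtained from $K_\xi$ by deleting $O(\ell)$ rows and columns. By Cauchy--Binet, its squared modulus is at most $\delta^{-O(\ell)}\det(\delta+K_\xi K_\xi^*)$ for any $\delta\in(0,1)$. The Fourier transform diagonalizes $K_\xi$, so $\ell^{-2}\log\det(\delta+K_\xi K_\xi^*)$ converges to the mean of
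\[
\log\Bigl(\delta+\bigl|\textstyle\sum_jc_je^{\langle\xi+i\vartheta,e_j\rangle}\bigr|^2\Bigr).
\]
This mean tends to $2R(\xi)$ as $\delta\to0$.
\end{proof}

\subsection{The lower bound}

\begin{prop}\label{lower}
We have $\liminf n^{-2}\log Y_n(e^{-tn})\ge F(t)$.
\end{prop}

\begin{proof}
Let $h$ be admissible, and extend it continuously to the plane. We first recall why $D_n$ has height functions $H_n=nh(\cdot/n)+o(n)$. Multiply $h$ by a constant slightly less than $1$, compose it with a short flow that points into the Lipschitz domain $\Omega$, and mollify. By a diagonal argument, it is thus enough to treat a smooth function whose current lies in the interior of $\cP$ near $\overline\Omega$. Write this current as $\sum_jp_je_j$, with smooth $p_j>0$ and $\sum_jp_j=1$. When the $p_j$ are constant, the increments $p_j-1/d$ define an affine function plus a periodic one. Adding this periodic correction, with slowly varying coefficients, to $nh(\cdot/n)$ gives a function whose increments are $p_j-1/d+O(1/n)\in[-1/d,1-1/d]$. Rounding it down to the correct classes modulo $1$ gives a height function.

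Put $f=h-h_0$. Then $H_n-H_n^0$ differs from $nf\circ\gamma$ along the boundary by at most some $r_n=o(n)$. Choose $q=q_n\to\infty$ with $q^2r_n=o(n)$ and $q=o(n)$. Divide the ports into $q$ blocks of size $O(n/q)$, and apply Lemma \ref{ports} to the covering of $H_n$. The value of $\chi$ on an interval is the increment of $H_n-H_n^0$ along it. Hence $v_i$ is at most $2qr_n$ plus $n$ times the negative variation of $f$ on the corresponding arc. These negative variations sum to $\TV(f)/2$. We obtain a covering with at most
\[
n\TV(f)+o(n)
\]
ports. Its height function $H_n'$ can be chosen to agree with $H_n$ at the ends of all blocks. So $|H_n'-H_n|\le A_n$ on the boundary, for an integer $A_n=O(n/q)=o(n)$.

Let $H_n''$ be the pointwise median of $H_n-A_n$, $H_n'$ and $H_n+A_n$. This is a height function, it has the same ports as $H'_n$, and it equals $nh(\cdot/n)+o(n)$ throughout $D_n$. Let $S$ be the set of vertices of $G_n$ covered by these ports.

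Fix $\eta>0$. By the theorems of Rademacher, Lebesgue and Vitali, there are finitely many disjoint closed squares $Q_\alpha$, whose doubles lie in $\Omega$, with the following properties. The function $h$ is differentiable at the centre of $Q_\alpha$, with current $J_\alpha$. Theorem \ref{known}(iii) applies to $H''_n$, $nQ_\alpha$, $J_\alpha$ and $\eta$ for all large $n$. Finally, $\sum_\alpha|Q_\alpha|\sigma(J_\alpha)\ge\Ent(h)-\eta$. Modifications of $H_n''$ in different squares are independent and do not change the ports. Hence
\[
\log\PM(G_n-S)\ge n^2\bigl(\Ent(h)-\eta-\eta|\Omega|\bigr).
\]
Since $|S|\le n\TV(f)+o(n)$, the proposition follows.
\end{proof}

\subsection{Duality}

\begin{prop}\label{duality}
The infimum of $\cD(g)$ over smooth $g$ with $|g|\le t$ equals $F(t)$.
\end{prop}

\begin{proof}
Let $g$ range over the Lipschitz functions on $\overline\Omega$ with $|g|\le t$ on $\partial\Omega$ only. Let $J$ range over the measurable maps $\Omega\to\cP$, which form a weakly compact convex subset of $L^2$. The functional
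\[
\mathcal L(J,g)=\int_\Omega\bigl(\sigma(J)+\langle\nabla g,J\rangle\bigr)-\oint g\,dh_0
\]
is concave and upper semicontinuous in $J$, and affine and continuous in $g$. By the minimax theorem \cite{Si}, $\inf_g\max_J\mathcal L=\max_J\inf_g\mathcal L$.

By Theorem \ref{known}(i), $\max_J\mathcal L=\cD(g)$. On the other side, compactly supported $g$ are unconstrained, so $\inf_g\mathcal L=-\infty$ unless $J$ is divergence free. In that case $J=\nabla^\perp h$ for an admissible $h$, and Stokes' theorem gives
\[
\mathcal L=\Ent(h)+\oint g\,d(h-h_0).
\]
The infimum of this over $g$ is $\Ent(h)-t\TV(h-h_0)$. Thus $\inf_g\cD(g)=F(t)$.

Truncating $g$ to $[-t,t]$ preserves its boundary values, and does not increase $\cD$ because $R\ge R(0)$. Finally, extend the truncated function to a Lipschitz function on the plane with $|g|\le t$, and mollify. The values of $\cD$ converge.
\end{proof}

\subsection{Proof of Theorem \ref{main}}

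We begin with the properties of $\cN$. Let $h,h'$ be maximizers for the same $t$, with currents $J,J'$. Their average does no better, so $\sigma$ is affine on the segment $[J,J']$ almost everywhere. By Theorem \ref{known}(i), at almost every point either $J=J'$ or the segment lies in $\partial\cP$. In both cases $\sigma(J)=\sigma(J')$. Hence $\Ent(h)=\Ent(h')$, and so $\TV(h-h_0)=\TV(h'-h_0)$. Thus $\cN(t)$ is well defined, and $-2\cN(t)$ is a subgradient of the convex function $F$.

If $t_i\to t>0$, then any limit point of the maximizers $h_{t_i}$ is a maximizer for $t$. The two terms in \eqref{F} are upper semicontinuous and their sum converges, so each converges. Therefore $\cN$ is continuous, $F'=-2\cN$, and $\cN$ is nonincreasing.

Comparison with a constant function gives
\[
\Ent(h_t)-2t\cN(t)\ge|\Omega|\sigma(0)-t\TV(h_0).
\]
Since $\Ent\le|\Omega|\sigma(0)$, it follows that $2\cN(t)\le\TV(h_0)$, and that $\Ent(h_t)\to|\Omega|\sigma(0)$ as $t\to0$. Every limit point of $h_t$ is then constant. Lower semicontinuity of $\TV$ gives $2\cN(0+)=\TV(h_0)$.

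We turn to \eqref{weyl}. Lemma \ref{sandwich}, Propositions \ref{upper}--\ref{duality} and \eqref{HL} show that, for every $t>0$,
\[
\frac1{2n^2}\sum_j\log(e^{-4tn}+s_j^2)\to F(t),\qquad
\frac1{n^2}\sum_j\log(e^{-2tn}+\theta_j^2)\to F(t).
\]
Both sums are convex in $t$, and $F$ is differentiable. So the derivatives converge as well. For the first sum this says that
\[
\Sigma_n(t):=\frac1n\sum_j\frac1{1+e^{4tn}s_j^2}\to\cN(t).
\]
For $0<\delta<t$ we have
\[
\Sigma_n(t+\delta)-\frac Nn\,e^{-4\delta n}\le\frac{\#\{j:s_j\le e^{-2tn}\}}n\le(1+e^{-4\delta n})\,\Sigma_n(t-\delta).
\]
Let $n\to\infty$ and then $\delta\to0$. The argument for the $\theta_j$ is the same. \qed

\section{The Aztec diamond and the hexagon}\label{solve}

We construct an admissible function $h$ together with a dual function $g$ that certifies its optimality. Put
\[
\tau=e^{2\pi i/m},\qquad \delta_l(x)=1-\Re(x\tau^{-l}),\qquad \Pi=\{x:\delta_l(x)>0\text{ for all }l\}.
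\]
Then $\Omega=\varrho\Pi$, where $\varrho=1/2$ for the Aztec diamond and $\varrho=3a/2$ for the hexagon. In both cases $2a\varrho\sin(\pi/d)=2c/m$.

Side $l$ is the side on which $\delta_l=0$. The ports on even sides are white; for the Aztec diamond we choose the colouring so that this holds. The function $h_0$ increases linearly by $2/m$ along each even side, and decreases linearly by $2/m$ along each odd side. In particular $\TV(h_0)=2$. On side $0$, the slope of $h_0$ is $a\cos(\pi/d)=\max_{J\in\cP}\Re J$. This is the largest slope that an admissible function can have there, and it is attained by the currents $e_0$ and $e_{-1}$.

\subsection{A complex coordinate for the slopes}

Let $n_j\in\mathbb R^2$ be the vector corresponding to $\omega^{-j}$, and let $\lambda_j(\zeta)=\log(1-\zeta\omega^{-j})$. Define the $\mathbb C^2$-valued function
\[
L(\zeta)=-2a\sin(\pi/d)\sum_j\lambda_j(\zeta)\,n_j,\qquad|\zeta|\le1,\quad\zeta^d\ne1 .
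\]

\begin{lemma}\label{slopes}
Let $\xi=\Re L(\zeta)$, and let $J$ be the current of an affine function with gradient $\pi^{-1}\Im L(\zeta)$. Then $J\in\cP$ and $\sigma(J)+\langle\xi,J\rangle=R(\xi)$. If $\zeta$ lies on the arc from $\omega^j$ to $\omega^{j+1}$, then $J=e_j$.
\end{lemma}

\begin{proof}
Let $|\zeta|<1$. The points $1/(\omega^j-\zeta)$ form an inscribed polygon with sides proportional to $a_j=|\zeta-\omega^j|^{-1}|\zeta-\omega^{j+1}|^{-1}$. Its $j$th side cuts off an arc of angle $2\pi p_j$, where
\[
p_j=\frac1d+\frac1\pi\Im(\lambda_{j+1}-\lambda_j)
\]
is the harmonic measure of the arc $(\omega^j,\omega^{j+1})$ seen from $\zeta$. When $d=4$ we have $a_0a_2=a_1a_3$. So in both cases $a_j$ is proportional to $e^{\langle\xi',e_j\rangle}$, where $\xi'=\frac2{da^2}\sum_je_j\log a_j$. The identities
\[
e_{j-1}+e_j=2a\cos(\pi/d)\,\omega^{-j},\qquad e_{j-1}-e_j=2ia\sin(\pi/d)\,\omega^{-j}
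\]
give $\xi'=\xi$ and $\sum_jp_je_j=J$. Now apply Theorem \ref{known}(ii). The case $|\zeta|=1$ follows by continuity.
\end{proof}

Expanding the logarithms gives $\langle x,L'(\zeta)\rangle=ad\sin(\pi/d)\,(x+\bar x\zeta^{d-2})/(1-\zeta^d)$. With $\zeta=u^{m/d}$, this becomes
\begin{equation}\label{linear}
\langle\varrho x,L(u^{m/d})\rangle=\frac{2c}m\int_0^u\Bigl(\frac xv+\bar xv\Bigr)\mu(v)\,dv,\qquad
\mu(v)=\frac m2\,\frac{v^{m/2-1}}{1-v^m}.
\end{equation}

\subsection{A Dirichlet problem on a slit domain}

Fix $k\in(0,1)$, and let $B(z)=\bigl(\frac{1+z}{1-z}\bigr)^{1/m}+\bigl(\frac{1-z}{1+z}\bigr)^{1/m}$. This function equals $2\cosh(\frac2m\operatorname{artanh}z)$, so it is a power series in $z^2$ with positive coefficients. Also $b(k)=\frac1\pi\int_0^\pi B(k\cos\vartheta)\,d\vartheta$, and hence $b'>0$. Put
\[
\Psi(z)=\frac{\sqrt{z^2-k^2}}\pi\int_{-k}^k\frac{B(y)\,dy}{(z-y)\sqrt{k^2-y^2}},
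\]
where the root behaves like $z$ at infinity. The function $\Psi$ is even, bounded and holomorphic on the sphere minus $[-k,k]$. For $|z|<1$,
\begin{equation}\label{BPsi}
B(z)-\Psi(z)=\frac{\sqrt{z^2-k^2}}\pi\int_{-k}^k\frac{B(z)-B(y)}{z-y}\,\frac{dy}{\sqrt{k^2-y^2}} .
\end{equation}
The integral here is odd, holomorphic and real on the real axis. So $\Re\Psi=B$ on both sides of $[-k,k]$, and $\Psi(\pm i0)=2$. We claim that
\begin{equation}\label{abel}
\begin{aligned}
B(z)-\Psi(z)&=z\int_k^z\frac{b'(\kappa)\,d\kappa}{\sqrt{z^2-\kappa^2}}&&(k<z<1),\\
\Im\Psi(z-i0)&=z\int_z^k\frac{b'(\kappa)\,d\kappa}{\sqrt{\kappa^2-z^2}}&&(0<z<k).
\end{aligned}
\end{equation}
By linearity, it suffices to check this with $B$ replaced by $z^{2j}$. Then $b(k)=\beta_jk^{2j}$, where $\beta_j=4^{-j}\binom{2j}j$, and \eqref{BPsi} equals
\[
\sqrt{z^2-k^2}\,\sum_{r<j}\beta_rk^{2r}z^{2j-2r-1}.
\]
Since $(2r+2)\beta_{r+1}=(2r+1)\beta_r$, the derivative in $k$ telescopes to $-b'(k)z/\sqrt{z^2-k^2}$. Integrating from $k=z$ proves both formulas.

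Define $\rho\in(0,1)$ by $\rho^m=(1-k)/(1+k)$. Let $V$ be the sphere minus the $m$ slits $\Gamma_l=\tau^l[\rho,1/\rho]$. On $V$, set
\[
\varphi(u)=\Psi\Bigl(\frac{1-u^m}{1+u^m}\Bigr).
\]
This function is invariant under $u\mapsto\tau u$ and $u\mapsto1/u$, and satisfies $\varphi(\bar u)=\overline{\varphi(u)}$. Also $\varphi(0)>0$. It continues analytically to $\tau^l$ from either side of $\Gamma_l$, with value $2$. For $r>0$ we have
\begin{equation}\label{ray}
\Re\varphi(r)\le r+1/r,\qquad\text{with equality exactly on }[\rho,1/\rho].
\end{equation}

The substitution $z=(1-v^m)/(1+v^m)$ gives $B(z)=v+1/v$ and $\mu(v)\,dv=-dz/(2z\sqrt{1-z^2})$. By \eqref{abel} and Fubini's theorem,
\begin{align}
T&:=\int_0^\rho\Bigl(v+\frac1v-\varphi(v)\Bigr)\mu(v)\,dv=\frac12\int_k^1\eK'(\kappa)\,b'(\kappa)\,d\kappa,\label{T}\\
S&:=\int_\rho^1\Im\varphi(v+i0)\,\mu(v)\,dv=\frac12\int_0^k\eK(\kappa)\,b'(\kappa)\,d\kappa .\label{S}
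\end{align}
From now on we take $t=2cT/m$, as in \eqref{param}.

\subsection{Critical points}

For $x\in\overline\Pi$, put
\[
f_x(u)=\frac xu+\bar xu-\varphi(u),\qquad\Phi_x(u)=\int_0^uf_x(v)\,\mu(v)\,dv .
\]
The integral is taken in the simply connected set $V\cap\{|u|\le1\}$. Let $C_l$ be the open arc of the unit circle from $\tau^l$ to $\tau^{l+1}$. We have $f_x(1/\bar u)=\overline{f_x(u)}$, so $f_x$ is real on these arcs. Moreover
\begin{equation}\label{arc}
\frac d{d\vartheta}\Phi_x(e^{i\vartheta})=-\frac m4\,\frac{f_x(e^{i\vartheta})}{\sin(m\vartheta/2)},
\end{equation}
and
\begin{equation}\label{slit}
\Re f_x(u)=-\delta_l(x)\,(|u|+|u|^{-1})\qquad\text{on }\Gamma_l .
\end{equation}

Let $x\ne0$, so that $f_x$ has simple poles at $0$ and $\infty$. Suppose that $\epsilon$ is real and that $\Re f_x+\epsilon$ does not vanish on the slits. Then $f_x+\epsilon$ has winding number zero around each slit. By the argument principle,
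\begin{equation}\label{two}
f_x+\epsilon\text{ has exactly two zeros in }V,\text{ counted with multiplicity.}
\end{equation}

For $x\in\Pi\setminus\{0\}$, this applies with $\epsilon=0$. By symmetry, either exactly one zero lies in the open unit disc, or both lie on the unit circle. In the second case they lie on the same arc $C_l$, because $f_x$ is negative at both ends of every arc. Let $u(x)$ be the zero in the disc in the first case, and the first zero along $C_l$ in the second. Put $u(0)=0$. By Hurwitz's theorem applied to $uf_x(u)$, the map $x\mapsto u(x)$ is continuous on $\Pi$. Define real functions $g$ and $h$ on $\Omega$ by
\begin{equation}\label{gh}
g(\varrho x)+i\pi h(\varrho x)=\frac{2c}m\,\Phi_x(u(x)).
\end{equation}
Since $\Phi_{\tau x}(\tau u)=-\Phi_x(u)$, both functions change sign under rotation by $\tau$.

\begin{lemma}\label{grad}
The functions $g$ and $h$ are $C^1$ in $\Omega$, and $h$ is admissible. Its current $J$ satisfies $\sigma(J)+\langle\nabla g,J\rangle=R(\nabla g)$.
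\end{lemma}

\begin{proof}
Let $x'\to x$, and write $u=u(x)$ and $u'=u(x')$. If $u$ is a simple zero of $vf_x(v)$, then $u'-u=O(|x'-x|)$ and $\Phi_x'(u)=0$. If it is a double zero, then $u'-u=O(|x'-x|^{1/2})$ and $\Phi'_x(u)=\Phi_x''(u)=0$. In both cases $\Phi_x(u')-\Phi_x(u)=o(|x'-x|)$. The remaining difference $\Phi_{x'}(u')-\Phi_x(u')$ is given by \eqref{linear}. Hence
\[
(\nabla g+i\pi\nabla h)(\varrho x)=L\bigl(u(x)^{m/d}\bigr),
\]
and Lemma \ref{slopes} applies.
\end{proof}

\subsection{Boundary values}

\begin{lemma}\label{bdry}
The function $g$ is bounded, and has a limit in $[-t,t]$ at each boundary point other than a corner. On $\partial\Omega$ we have
\[
g\,d(h-h_0)=-t\,|d(h-h_0)|,\qquad\text{and}\qquad\TV(h-h_0)=4cS/\pi .
\]
\end{lemma}

\begin{proof}
Near $\tau^l$, on either side of the slit, $\Phi_x(u)$ equals $(-1)^l\delta_l(x)\log(1-u\tau^{-l})$ plus a function that is continuous in $(x,u)$ up to the boundary. There $f_x$ is Lipschitz, uniformly in $x$, and $|f_x(\tau^l)|=2\delta_l(x)$. Hence $|u(x)-\tau^l|$ is at least a constant times $\delta_l(x)$. It follows that $g$ is bounded, and that the logarithmic term at $u=u(x)$ tends to zero when $\delta_l(x)\to0$.

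By symmetry we only consider side $0$. Its upper corner is $x_*=1+iy_*$, where $y_*=\tan(\pi/m)$. Let $x_0=1+iy$ with $|y|<y_*$. By \eqref{T} and \eqref{slit}, $\Re\Phi_{x_0}=T$ on both sides of $[\rho,1]$. Thus $g(\varrho x)\to t$ along every sequence $x\to x_0$ for which $u(x)$ approaches $\Gamma_0$. By \eqref{slit}, any other limit point of $u(x)$ is a zero of $f_{x_0}$ in $V$.

The function $f_{x_0}$ has at most one zero in $V$, counted with multiplicity. Indeed, it is analytic on $C_0$ up to the endpoint $1$, where it vanishes. So for small $\epsilon$ of a suitable sign, $f_{x_0}+\epsilon$ has a zero on $C_0$ that tends to $1$ as $\epsilon\to0$. The claim now follows from \eqref{two} and Hurwitz's theorem.

If there is no zero, then $g$ has the limit $t$ at $\varrho x_0$. Suppose that there is a zero $u_0$. By symmetry it lies on the unit circle. It lies on $C_0$ or $C_{-1}$, since $f_{x_0}$ is negative at both ends of the other arcs. For $x\in\Pi$ near $x_0$, both zeros of $f_x$ then lie on this arc. One tends to $u_0$ and the other tends to $1$. By Lemma \ref{slopes}, the current of $h$ near $\varrho x_0$ is $e_0$ or $e_{-1}$, so $d(h-h_0)=0$ on the side near this point. The limit of $g$ is $t$ if $u_0\in C_0$, and is $\frac{2c}m\Re\Phi_{x_0}(u_0)$ if $u_0\in C_{-1}$.

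We show that $|\Re\Phi_{x_0}(u_0)|\le T$. After complex conjugation we may take $u_0\in C_0$. The function $f_{x_0}$ is negative near $\tau$, so it is positive between $1$ and $u_0$. By \eqref{arc}, $\Re\Phi_{x_0}(u_0)\le T$. For the lower bound, note that
\[
f_{x_*}(e^{i\vartheta})-f_{x_0}(e^{i\vartheta})=2(y_*-y)\sin\vartheta\ge0\quad\text{on }C_0 .
\]
Hence $\Re\Phi_{x_0}\ge\Re\Phi_{x_*}$ on $C_0$. By \eqref{ray}, $\Re f_{x_*}\ge0$ on both rays that bound the sector $0<\arg u<2\pi/m$. The sector has opening less than $\pi$, and $f_{x_*}=O(|u|+|u|^{-1})$. By the Phragm\'en--Lindel\"of principle,
\begin{equation}\label{corner}
f_{x_*}>0\quad\text{on }C_0 .
\end{equation}
So $\Re\Phi_{x_*}$ decreases along $C_0$. Its value at $\tau$ is $-T$, because $x_*$ also lies on side $1$. This gives the lower bound.

Since $h$ is admissible, $d(h-h_0)\le0$ on side $0$. We have shown that this measure vanishes wherever $g\ne t$. This proves the first identity.

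By \eqref{corner}, $u(x)\in C_0$ for all $x\in\Pi$ near $x_*$. By \eqref{arc}, $\Im\Phi_x$ is constant on $C_0$. Therefore
\[
h(\varrho x_*)=\frac{2c}{\pi m}\Im\Phi_{x_*}(1+i0)
=\frac{2c}{\pi m}\Bigl(y_*\int_0^1\Bigl(\frac1v-v\Bigr)\mu(v)\,dv-S\Bigr)
=\frac1m-\frac{2cS}{\pi m}.
\]
Here we used $\int_0^\infty\frac{\sinh s}{\sinh(ms/2)}\,ds=\frac\pi m\tan\frac\pi m$. At the lower corner, $h$ takes the opposite value. Thus $h-h_0$ decreases by $4cS/(\pi m)$ along side $0$. Summing over the $m$ sides gives the second identity.
\end{proof}

\subsection{Proof of Theorem \ref{explicit}}

Let $h'$ be admissible, with current $J'$. By Lemma \ref{grad} and Theorem \ref{known}(i),
\[
\sigma(J')-\sigma(J)\le-\langle\nabla g,J'-J\rangle\quad\text{almost everywhere.}
\]
Integrate this over $r\Omega$, apply Stokes' theorem, and let $r\uparrow1$. On $\partial\Omega$, the functions $g(r\,\cdot)$ converge in $L^1$ by Lemma \ref{bdry}. The tangential derivatives of $(h'-h)(r\,\cdot)$ are bounded and converge weakly. We obtain
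\begin{align*}
\Ent(h')-\Ent(h)&\le-\oint g\,d(h'-h_0)+\oint g\,d(h-h_0)\\
&\le t\TV(h'-h_0)-t\TV(h-h_0).
\end{align*}
Hence $h$ is a maximizer in \eqref{F}, and $\cN(t)=2cS/\pi$. With \eqref{T} and \eqref{S}, this proves \eqref{param}. Differentiation in $k$ gives the density.

Since $b$ is bounded on $(0,1)$, we have $t\to0$ as $k\to1$. As $k\to0$, \eqref{T} gives
\[
t\to t_*=c\int_0^\infty\frac{\cosh s-1}{\sinh(ms/2)}\,ds .
\]
The substitution $y=\cosh s$ turns this into
\[
t_*=\int_1^\infty\frac{dy}{2y(y+1)}=\frac12\log2\quad(m=4),\qquad
t_*=\int_1^\infty\frac{3\,dy}{(y+1)(4y^2-1)}=\frac12\log\frac{27}{16}\quad(m=6).
\]
In the same limit $\cN(t)\to0$, so $\cN=0$ on $[t_*,\infty)$ by monotonicity. Finally, $\cN(0+)=\frac12\TV(h_0)=1$ by Theorem \ref{main}. \qed

\section{Discussion on finer scales and other graphs}\label{discuss}

Theorem \ref{main} counts singular values up to an error $o(n)$. It does not locate an individual singular value, and (A1) and (A2) allow $o(n)$ outliers. Nor does it describe the singular values that tend to zero at a subexponential rate. In this sense our answer to Propp's question is an asymptotic one.

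Simple connectivity is used in the sign argument of Lemma \ref{sandwich} and in the planarity argument of Lemma \ref{ports}. We expect the limit law to extend to regions with holes and to other periodic bipartite planar graphs, but we do not prove this. On such graphs $\sigma$ need not vanish on $\partial\cP$, so our proof that $\cN$ is continuous would also have to be replaced.

\end{document}
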